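\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate,geometry}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\per}{per}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ab}{\mathbf A}
\newcommand{\err}{\mathsf{Err}}
\newcommand{\rr}{\mathsf r}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The vortex lattice in the whole bulk regime]{Near Optimality of the Abrikosov Lattice and Singly Quantized Vortices in the Whole Bulk Regime}
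\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ginzburg-Landau energy of an extreme type-II superconductor whose applied field is any fixed fraction $b\in(0,1)$ of the second critical field. We prove that the circular cell (Wigner-Seitz) approximation is an exact lower bound for the bulk energy, with no assumption on the number, the degrees or the positions of the vortices. It follows that, for every $b$, the triangular Abrikosov lattice attains the ground state energy up to a relative error of $0.5\%$, and that at least nine tenths of the flux of any minimizer is carried by vortices of degree exactly one. The proof is a vortex growth construction which loses no constant. It is non-perturbative and needs no computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The mixed phase}

Between its first and second critical fields, a type-II superconductor lets the magnetic flux pass through quantized vortices. Following Abrikosov \cite{Ab} and Kleiner, Roth and Autler \cite{KRA}, one expects that, throughout this range,
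\begin{itemize}
\item each vortex carries one quantum of flux;
\item the triangular arrangement of the vortices has the least energy.
\end{itemize}
Mathematical results on these predictions concern the two ends of the range. At low fields the vortices are far apart and behave like point charges. Close to the second critical field the order parameter is almost in the lowest Landau level. In between, the size of a vortex is comparable to its distance from the next one, and there is no small parameter.

For intermediate fields, physicists have long used the \emph{circular cell method} \cite{Ih,PKRB,Br}. It replaces the hexagon around a vortex by a disk of the same area, which leaves an ordinary differential equation. Numerically, the result is very close to the energy of the triangular lattice. In this paper we show that it is a lower bound for the energy of \emph{every} configuration, and we deduce quantitative forms of both predictions at all fields of the bulk regime.

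\subsection{The Ginzburg-Landau functional}

Let $\Omega\subset\R^2$ be bounded, smooth and simply connected. For a Ginzburg-Landau (GL) parameter $1/\eps$ and an applied field $b\eps^{-2}$, with $b\in(0,1)$ fixed, the energy is
\[
\mathcal E_{b,\eps}(\Psi,\Ab)=\int_\Omega\Big(|(\nabla-\ii b\eps^{-2}\Ab)\Psi|^2+\frac{(1-|\Psi|^2)^2}{2\eps^2}+\frac{b^2}{\eps^4}|\curl\Ab-1|^2\Big).
\]
A minimizer $(\Psi_*,\Ab_*)$ is smooth in the Coulomb gauge and satisfies $|\Psi_*|\le1$ \cite{SS2}. The number of flux quanta applied to the sample is
\[
N_\eps=\frac{b|\Omega|}{2\pi\eps^2}.
\]

Set $\nabla_\Ab=\nabla-\ii\Ab$, $\Ab_0=\frac12(-x_2,x_1)$ and
\[
\cG_b(u,\Ab;D)=\int_D\Big(b|\nabla_\Ab u|^2-|u|^2+\tfrac12|u|^4\Big).
\]
The bulk energy is
\[
g(b)=\lim_{L\to\infty}L^{-2}\inf\big\{\cG_b(u,\Ab_0;(0,L)^2):\ u\in H^1_0\big\}.
\]
Sandier and Serfaty \cite{SS1} (see also \cite{AS,FK}) proved that
\begin{equation}\label{bulk}
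\mathcal E_{b,\eps}(\Psi_*,\Ab_*)=\big(|\Omega|(g(b)+\tfrac12)+o(1)\big)\eps^{-2}\qquad\text{as }\eps\to0 .
\end{equation}

Let us recall what is known beyond \eqref{bulk}. For fields $\ll\eps^{-2}$, the positions of the vortices are governed by a Coulomb energy \cite{SS3}, and this energy was recently shown to be minimized by the triangular lattice \cite{O1} (see also \cite{MS}). As $b\to1$, one is led to a quartic problem in the lowest Landau level \cite{AS,FK}. Its minimum was identified with the triangular ratio $\beta_\triangle=1.1595\ldots$ by Di Fratta and Slastikov \cite{DS}, using \cite{O2}. Both results are asymptotic. At a given intermediate $b$, the best estimates we know of are
\[
-\tfrac12(1-b)^2\le g(b)\le-\tfrac1{2\beta_\triangle}(1-b)^2,
\]
which differ by $16\%$.

Concerning vortices at fixed $b$, Correggi and Kachmar \cite{CK} constructed almost uniformly distributed vortex balls with positive degrees, provided $b$ is small. They left open whether the degrees are equal to one.

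\subsection{The effective energy}

The disk of radius $R=\sqrt2$ carries one flux quantum. Restricting $\cG_b$ to the functions $f(r)\ee^{\ii\vartheta}$ on this disk, and dividing by its area, gives the \emph{circular cell energy}
\begin{equation}\label{cell}
g_\circ(b)=\min_f\int_0^R\Big(b(f'^2+v^2f^2)-f^2+\tfrac12f^4\Big)r\dd r,\qquad v(r)=\frac1r-\frac r2 .
\end{equation}

\begin{theorem}[Circular cell bound]\label{thm1}
Let $b\in(0,1)$ and let $D\subset\R^2$ be a bounded open set with connected complement. Then
\[
\cG_b(u,\Ab_0;D)\ge g_\circ(b)\,|D|\qquad\text{for every }u\in H^1_0(D;\mathbb C).
\]
In particular, $g(b)\ge g_\circ(b)$.
\end{theorem}

Let $\Lambda=a(\Z+\ee^{\ii\pi/3}\Z)$, with $a^2=4\pi/\sqrt3$, be the triangular lattice whose cells have area $2\pi$. Abrikosov's function is $\theta(z)=\sigma(z)\ee^{-|z|^2/4}$, where $\sigma$ is the Weierstrass function of $\Lambda$. We denote by $g_\triangle(b)$ the infimum of the energy $\cG_b(\cdot,\Ab_0)$ per unit area among the $u\in H^1_{\rm loc}$ such that $u/\theta$ is $\Lambda$-periodic. This is the energy of the triangular vortex lattice. Cutting off near the boundary of a large square shows that $g\le g_\triangle$.

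\begin{theorem}[Near optimality of the triangular lattice]\label{thm2}
For every $b\in(0,1)$,
\[
g_\circ(b)\le g(b)\le g_\triangle(b)\le g_\circ(b)+\min\Big\{\frac b{300},\frac{(1-b)^2}{480}\Big\}.
\]
In particular, $g(b)\le g_\triangle(b)\le0.995\,g(b)<0$.
\end{theorem}

\subsection{Vortex structure}

For a closed set $K$, we write $K^\tau=\{\dist(\cdot,K)\le\tau\}$ and $\per K=\lim_{\tau\to0_+}\tau^{-1}|K^\tau\setminus K|$.

\begin{theorem}[Singly quantized vortices]\label{thm3}
For every $b\in(0,1)$ there are $t_b,C_b,\eps_b>0$ with the following property. If $\eps<\eps_b$ and $(\Psi_*,\Ab_*)$ minimizes $\mathcal E_{b,\eps}$, then there are pairwise disjoint closed connected sets $K_0\supset\R^2\setminus\Omega$ and $K_1,\dots,K_n\subset\Omega$ such that:
\begin{enumerate}[\rm i)]
\item $|\Psi_*|>t_b$ outside $\bigcup_k K_k$, and $\sum_k\per K_k\le C_b\,\eps N_\eps$;
\item the degrees $d_k=\deg(\Psi_*,\partial K_k)$, $k\ge1$, satisfy
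\[
\big|\#\{k:d_k=1\}-N_\eps\big|\le\frac{N_\eps}{10},\qquad\sum_{k:\,d_k\ne1}|d_k|\le\frac{N_\eps}{10}.
\]
\end{enumerate}
\end{theorem}

The sets $K_k$ play the role of the vortex balls of \cite{CK}. By i), those of degree one have size $O(\eps)$ on average. The theorem excludes, at every field, ground states made mostly of multiply quantized vortices, as well as ground states with many antivortices.

\begin{remark}[What remains open]
We do not prove Abrikosov's conjecture $g=g_\triangle$. It cannot follow from Theorem \ref{thm1} alone: as $b\to1$, the circular cell gives the ratio $1.1576\ldots$ instead of $\beta_\triangle$ \cite{PKRB}. Also, Theorem \ref{thm3} allows a fraction of exceptional vortices, and a set of degree one may contain more than one zero.
\end{remark}

\begin{remark}[Method and related ideas]
Theorem \ref{thm1} is a nonlinear counterpart of the bound of Lieb and Narnhofer for jellium \cite{LN,SM}. The idea of growing and merging the vortex cores is due to Jerrard \cite{J} and Sandier \cite{Sa}. To avoid losing constants, we grow parallel sets instead of balls, starting from \emph{every} sublevel set of $|u|$. The resulting inequalities are superposed with weights given by F.~Riesz's rising sun lemma, and are combined with a weighted Bogomolny inequality \cite{Bo}. The ratio $\alpha$ below was used for isolated vortices in \cite{GS}. For a single vortex in a disk, without magnetic field, minimality of the radial solution was proved recently in \cite{CLWY,IN}; we do not use this result.
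\end{remark}

\section{Proof of Theorem \ref{thm1}}

We fix $b\in(0,1)$ and set $W(t)=b^{-1}(\frac12t^4-t^2)$, so that $b^{-1}\cG_b=\int|\nabla_\Ab u|^2+W(|u|)$. We also use the area variable $s=r^2/2\in[0,1]$. Note that
\[
rv=1-s,\qquad v'+v/r=-1 .
\]
A subscript $R$ denotes the value at $r=R$.

\subsection{The radial profile}

An integration by parts gives
\begin{equation}\label{bog}
\int_0^R(f'^2+v^2f^2)r\dd r=\int_0^R\big((f'-vf)^2+f^2\big)r\dd r .
\end{equation}
The square $(f'-vf)^2$ vanishes when $f^2$ is a multiple of $h(s)=s\ee^{1-s}$. Since $\int_0^1h\dd s=\ee-2$ and $\int_0^1h^2\dd s=(\ee^2-5)/4$, optimizing the multiple gives
\begin{equation}\label{lll}
g_\circ(b)\le-\frac{(1-b)^2}{2\beta_\circ},\qquad\beta_\circ=\frac{\ee^2-5}{4(\ee-2)^2}<1.158 .
\end{equation}
Hence \eqref{cell} has a minimizer $f$ which is positive on $(0,R]$. It solves
\begin{equation}\label{ode}
f''+f'/r=(v^2-Q)f,\qquad f'(R)=0,\qquad\text{where }Q=(1-f^2)/b,
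\end{equation}
and $f/r$ is a positive analytic function of $s\in[0,1]$. We define
\[
\alpha=\frac{f'}{vf},\qquad\beta=1-\alpha,\qquad\Theta=Q-\alpha,\qquad\zeta=f^2(1-\alpha^2).
\]
These functions are analytic in $s\in[0,1]$, and $\beta(0)=0$. Equation \eqref{ode} reads
\begin{equation}\label{ric}
v\alpha'=v^2(1-\alpha^2)-\Theta .
\end{equation}
In particular $\alpha_R=Q_R$.

\begin{lemma}\label{profile}
On $(0,R)$ we have $0<\alpha<1$ and $\Theta>0$, and $\zeta$ is increasing. Moreover $\beta_R>0$, $f_R\le1$, and $\Theta=O(v^2)$ as $r\to R$.
\end{lemma}

\begin{proof}
Suppose that $f'$ has a first zero $r_1<R$. Then $v^2-Q\le0$ at $r_1$, and $(v^2-Q)'<0$ wherever $f'\le0$ and $r<R$. Since $(rf')'=r(v^2-Q)f$, the function $rf'$ decreases strictly on $[r_1,R]$, which contradicts $f'(R)=0$. So $\alpha>0$, $Q$ is strictly decreasing, and $Q_R=\alpha_R\ge0$.

With $\chi=rf\ee^{-r^2/4}$, \eqref{ric} gives $(\chi\,rv\beta)'=\chi\,r(Q-1)$. The function $\chi\,rv\beta$ vanishes at $0$ and at $R$. Therefore $Q-1$ changes sign, once and from positive to negative. It follows that $\beta>0$ on $(0,R)$ and $\beta_R=1-Q_R>0$.

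Finally, \eqref{ric} gives
\[
(rv\Theta)'=rv\big(Q'-v(1-\alpha^2)\big)<0,\qquad\zeta'=2\alpha f^2\Theta/v .
\]
The first right-hand side is $O(v^2)$ near $R$. Integrating from $R$ gives the remaining claims.
\end{proof}

We will use the notation
\[
J=vf^2,\qquad Y=2v\zeta,\qquad Z=v^2\zeta=v^2f^2-f'^2,\qquad\bar Z=\int_0^RZ\,r\dd r,
\]
\[
\mathrm d\nu=\frac{v}{r}\dd r,\qquad\Pi(r)=\int_r^RY\dd\nu .
\]
The function $Y$ is analytic on $[0,R]$, positive inside, zero at $R$, and $O(r^3)$ at $0$. The measure $\nu$ has infinite mass near $0$. For $0<r\le q\le R$, we set
\begin{equation}\label{phi}
\phi_q(r)=r\,\nu(r,q)=\Big(1-\frac rq\Big)\Big(1-\frac{rq}2\Big)=\frac{(q-r)^2}2+v(q)(q-r).
\end{equation}
This is a convex decreasing function of $r$, with values in $[0,1]$.

\subsection{Choice of the weights}

The next lemma pairs an inner radius $p$, where a growth process will start, with an outer radius $q$, where it will stop.

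\begin{lemma}\label{weights}
There is a finite positive measure $\lambda$ on $\{0<p<q<R\}$ such that $M(r,r')=\lambda\{p<r,\ q>r'\}$ and $m(r)=M(r,r)$ satisfy, for $0<r<R$:
\begin{enumerate}[\rm a)]
\item $\int_{p<r<q}\nu(r,q)\dd\lambda=\Pi(r)$;
\item $Y(r)\le m(r)\le2J(r)$;
\item $M(r,r')\ge m(r)v(r')/v(r)$ if $r'>r$, and the reverse inequality holds if $r'<r$;
\item $\lambda\{q>r\}\le2\zeta_Rv(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\mu>0$, let $E_\mu$ be the open set of the $r$ such that $\int_r^{r'}(Y-\mu)\dd\nu>0$ for some $r'>r$. It is relatively compact in $(0,R)$. By the rising sun lemma, if $(p,q)$ is a component of $E_\mu$ and $p<r<q$, then $q$ maximizes $r'\mapsto\int_r^{r'}(Y-\mu)\dd\nu$ on $[r,R]$. In particular $Y(q)=\mu$ and $Y'(q)\le0$. We write $q=q_\mu(r)$, and we put $q_\mu(r)=r$ if $r\notin E_\mu$. Define
\[
\lambda=\int_0^\infty\ \sum_{(p,q)\text{ component of }E_\mu}\delta_{(p,q)}\dd\mu .
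\]
By the area formula, and since $\zeta'\ge0$,
\begin{equation}\label{mass}
\lambda\{q\in I\}\le\int_I(Y')_-\le\int_I2\zeta|v'|\qquad\text{for every interval }I .
\end{equation}
This gives finiteness and d).

The function $\Phi(\mu)=\max_{r'\ge r}\int_r^{r'}(Y-\mu)\dd\nu$ is convex, with derivative $-\nu(r,q_\mu(r))$ almost everywhere. It equals $\Pi(r)$ at $\mu=0$ and vanishes for large $\mu$. This proves a).

By construction, $m(r)$ is the supremum over $r'>r$ of the $\nu$-average of $Y$ on $(r,r')$. So $m\ge Y$. For the upper bound, we must show that $\int_r^{r'}(Y-2J(r))\dd\nu\le0$. Where $J\le J(r)$, the integrand is nonpositive, because $Y\le2J$. Let $(r_1,r_2)$ be a component of $\{J>J(r)\}\cap(r,r')$, so that $J(r_1)=J(r)\le J(r_2)$. We have $Y\le4\beta J$ and
\[
(J/r)'=-2\beta Jv/r-J-f^2/r .
\]
Hence $Yv/r\le-2(J/r)'-2J$, and
\[
\int_{r_1}^{r_2}Y\dd\nu\le2J(r)\Big(\frac1{r_1}-\frac1{r_2}-(r_2-r_1)\Big)\le2J(r)\,\nu(r_1,r_2).
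\]
This proves b).

If $r'<r$, then \eqref{mass} and b) give
\[
M(r,r')-m(r)\le2\zeta(r)\big(v(r')-v(r)\big)\le\frac{m(r)}{v(r)}\big(v(r')-v(r)\big).
\]
If $r'>r$, it suffices to show that $q=q_\mu(r)>r'$ whenever $\mu':=\mu v(r)/v(r')<m(r)$. Note that $r\in E_\mu$. If $q\le r'$, then $Y\le2v(r)\zeta(q)\le\mu'$ on $[r,q]$, while $\int_q^{t}(Y-\mu)\dd\nu\le0$ for all $t>q$. All averages of $Y$ on intervals $(r,t)$ are then at most $\mu'$, a contradiction. This proves c).
\end{proof}

Two consequences of a) will be needed. Subtracting a) at $r_1$ from a) at $r_2>r_1$ gives
\[
\int_{r_1\le p<r_2}\nu(p,q)\dd\lambda=\int_{r_1}^{r_2}(m-Y)\dd\nu .
\]
Thus the $p$-marginal of $\lambda$ is absolutely continuous, and for every measurable $P\ge0$,
\begin{equation}\label{cancel}
\int\phi_q(p)P(p)\dd\lambda=\int_0^Rv(m-Y)P\dd r .
\end{equation}
Moreover, by Fubini's theorem,
\begin{equation}\label{total}
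\int\!\int_p^q\phi_q(r)\dd r\dd\lambda=\int_0^R\Pi\,r\dd r=\bar Z .
\end{equation}

\subsection{Growth of the sublevel sets}

We recall a form of Steiner's inequality due to Sz.-Nagy \cite{N}.

\begin{lemma}\label{steiner}
If $K\subset\R^2$ is compact and connected, then $\tau\mapsto|K^\tau|-\pi\tau^2$ is concave. In particular,
\[
|K^\tau|\le|K|+\tau\per K+\pi\tau^2,\qquad\per K^\tau\le\per K+2\pi\tau .
\]
If $K$ is closed and connected and has bounded complement, then $\tau\mapsto|K^\tau\setminus K|$ is concave.
\end{lemma}

\begin{proof}
Let $X\subset K$ be a finite $\delta$-net. For $\tau>\delta$, $X^\tau$ is a connected union of disks. The length $L(\tau)=\frac{\mathrm d}{\mathrm d\tau}|X^\tau|$ of its boundary is continuous and piecewise smooth. If $\Gamma$ is the total angle of the boundary arcs and $-\vartheta_k$ are the turning angles at the vertices, then
\[
L'=\Gamma-\sum2\tan(\vartheta_k/2)\le\Gamma-\sum\vartheta_k\le2\pi
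\]
by the Gauss-Bonnet formula. Let $\delta\to0$. For the last claim, apply the first one to the intersection of $K$ with a large disk.
\end{proof}

Until the end of this section, $D$ is as in Theorem \ref{thm1}, $\Ab$ is smooth in $D$, and $u\in C_c^\infty(D)$ satisfies $|u|\le1$. We set
\[
B=\curl\Ab,\qquad\err=\int_D|B-1|,\qquad N=\frac{|D|}{2\pi},
\]
\[
\rho=|u|,\qquad V=\operatorname{Im}(\nabla_\Ab u/u).
\]
Where $u\ne0$, we have $|\nabla_\Ab u|^2=|\nabla\rho|^2+\rho^2|V|^2$ and $\curl V=-B$. By Stokes' theorem, for every regular value $t>0$ of $\rho$,
\begin{equation}\label{stokes}
\int_{\{\rho=t\}}|V|\ge|\{\rho>t\}|-\err .
\end{equation}
Let $S(r)$ be the area of $\{\rho>f(r)\}$ and $P(r)$ the length of $\{\rho=f(r)\}$.

Fix $p$ such that $f(p)$ is a regular value. The set $\{\rho\le f(p)\}\subset\R^2$ has one unbounded component $K_0$ and finitely many bounded components $K_k$. Let $d_k$ be the degree of $u$ on $\partial K_k$ for $k\ge1$, and let $d_0=N-\sum_{k\ge1}d_k$. We let these sets evolve in a time variable $r\ge p$, as follows:
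\begin{itemize}
\item $K_0$, and every bounded set of nonzero degree, is replaced by its parallel sets at unit speed;
\item the bounded sets of degree zero do not move;
\item when some sets touch, they are replaced by their union, and their degrees are added.
\end{itemize}
There are finitely many mergers. At time $r$, let $n(r)$ be the number of bounded sets of nonzero degree, and define the \emph{defect}
\[
\cD(r)=|d_0|+\sum_{k\ge1,\ d_k\ne1}|d_k| .
\]
The perimeter is subadditive under unions. Hence Lemma \ref{steiner} gives
\begin{equation}\label{perim}
\sum_k\per K_k(r)\le P(p)+2\pi\int_p^rn ,
\end{equation}
and the area $\mathsf a(r)$ of $D\cap\bigcup_kK_k(r)$ satisfies
\begin{equation}\label{area}
\mathsf a(r)\le\mathsf a(p)+(r-p)P(p)+2\pi\int_p^r(r-r')n(r')\dd r',\qquad\mathsf a(p)=|D|-S(p).
\end{equation}

\begin{proposition}\label{growth}
For $q\in(p,R)$, let $\varpi_q=\min\{\phi_q/2,\,2-2\phi_q\}$ and
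\[
\Sigma(p,q)=\int_{\{\rho>f(p)\}}\big(|V|-v(q)\big)_+-(q-p)S(p)+\phi_q(p)P(p)+|D|\int_p^q\phi_q .
\]
Then
\[
\Sigma(p,q)\ge2\pi\int_p^q\varpi_q\,\cD\dd r-3\,\err .
\]
\end{proposition}

\begin{proof}
Consider a time interval $(r_1,r_2)$ without mergers. If $\chi$ is Lipschitz, vanishes on $K_0(r_1)$ and equals a constant $\chi_k$ on each bounded $K_k(r_1)$, then Stokes' theorem gives
\[
\int|\nabla\chi||V|\ge\Big|2\pi\sum_{k\ge1}\chi_kd_k-\int\chi B\Big| .
\]
For a growing bounded set, we take $\chi=(r_2-r_1-\dist(\cdot,K_k(r_1)))_+$. We obtain
\[
\int_{K_k(r_2)\setminus K_k(r_1)}|V|\ge\int_{r_1}^{r_2}\Big(2\pi|d_k|-\int_{D\cap K_k(r)}|B|\Big)\dd r .
\]
For $k=0$, we take $\chi=\min\{r_2-r_1,\dist(\cdot,K_0(r_1))\}$. By the definition of $d_0$, we get the same bound up to an error $(r_2-r_1)\err$.

The regions swept out by the sets are disjoint up to null sets, lie in $\{\rho>f(p)\}$, and have total area $\mathsf a(q)-\mathsf a(p)$. Summing over sets and time intervals, and using $2(q-p)<3$, we find
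\[
\int_{\{\rho>f(p)\}}\big(|V|-v(q)\big)_+\ge\int_p^q\Big(2\pi\sum_{k\ge0}|d_k|-\mathsf a\Big)\dd r-v(q)\big(\mathsf a(q)-\mathsf a(p)\big)-3\,\err .
\]
By \eqref{area} and the last expression in \eqref{phi}, the right-hand side is at least
\[
2\pi\int_p^q\Big(\sum_{k\ge0}|d_k|-\phi_qn\Big)\dd r-(q-p)\big(|D|-S(p)\big)-\phi_q(p)P(p)-3\,\err .
\]
Since $\sum_{k\ge0}d_k=N$, it remains to check that
\[
\sum_{k\ge0}|d_k|-\phi_qn-(1-\phi_q)\sum_{k\ge0}d_k\ge\varpi_q\cD .
\]
A bounded set of degree $d\ge1$ contributes $\phi_q(d-1)$ to the left-hand side, which is at least $\phi_qd/2$ if $d\ge2$. One of degree $d\le-1$ contributes at least $(2-2\phi_q)|d|$. The set $K_0$ contributes at least $\phi_q|d_0|$.
\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{lower}
There is a constant $C$, depending only on $b$, such that
\[
b^{-1}\cG_b(u,\Ab;D)\ge b^{-1}g_\circ(b)|D|+\int\Sigma\dd\lambda-C\,\err .
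\]
\end{proposition}

\begin{proof}
\emph{Step 1: a pointwise inequality.} For $0\le r\le R$ and $w\ge0$, let
\[
G(r,w)=\int_{p<r}\big(w-v(q)\big)_+\dd\lambda .
\]
Its derivative in $w$ at $w=v(r')$ is $M(r,r')$. By parts c) and d) of Lemma \ref{weights},
\begin{equation}\label{G}
G(r,w)\le G(r,v)+\frac m{2v}(w^2-v^2)\quad(0<r<R),\qquad G(R,w)\le\ze_Rw^2 .
\end{equation}
Here $v$, $m$ and the other radial functions are evaluated at $r$.

By part b), $f^2-m/(2v)=\eta\alpha^2f^2$ for some $\eta\in[0,1]$. For $X,w\ge0$,
\[
X^2+\eta\alpha^2f^2w^2\ge2\eta\alpha fXw+(1-\eta)(2f'X-f'^2).
\]
Moreover $2\eta\alpha ff'=2J-m$ and $2(1-\eta)f'^2=v(m-Y)$. Combining these facts with \eqref{G},
\begin{equation}\label{point}
X^2+f^2w^2\ge(2J-m)\frac X{f'}\,w+v(m-Y)\frac X{f'}+G(r,w)-G(r,v)+Z .
\end{equation}

\emph{Step 2: integration.} Let $\rr=f^{-1}(\min\{\rho,f_R\})$. On $\{0<\rho<f_R\}$, we apply \eqref{point} with $r=\rr$, $X=|\nabla\rho|$ and $w=|V|$, so that $X/f'=|\nabla\rr|$. By the coarea formula and \eqref{stokes}, the first two terms on the right contribute at least
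\[
\int_0^R(2J-m)S\dd r+\int_0^Rv(m-Y)P\dd r-C\,\err .
\]
The second integral is finite. Indeed, $v(m-Y)\le2f'^2$, so that
\begin{equation}\label{Pbound}
\int_0^Rv(m-Y)P\dd r\le2\max f'\int_D|\nabla\rho| .
\end{equation}

On $\{\rho\ge f_R\}$, we have $\rho^2-\zeta_R\ge\alpha_R^2\rho^2$. Hence
\[
|\nabla_\Ab u|^2\ge G(R,|V|)+2\alpha_R\rho|\nabla\rho||V| .
\]
By \eqref{stokes}, the integral of the last term is at least $\alpha_R\int(\rho^2-f_R^2)_+-\err$. Furthermore,
\[
W(\rho)+\alpha_R(\rho^2-f_R^2)\ge W(f_R),
\]
because $W$ is a convex function of $\rho^2$ with slope $-Q_R=-\alpha_R$ at $f_R^2$.

The terms $G(\rr,|V|)$ from both regions add up to
\[
\int\!\int_{\{\rho>f(p)\}}\big(|V|-v(q)\big)_+\dd\lambda
=\int\big(\Sigma+(q-p)S(p)\big)\dd\lambda-\int_0^Rv(m-Y)P\dd r-|D|\bar Z,
\]
by \eqref{cancel} and \eqref{total}. The perimeter terms cancel. Writing $S(r)=|\{\rr>r\}|$, we arrive at
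\begin{equation}\label{almost}
b^{-1}\cG_b(u,\Ab;D)\ge\int_{\{\rho>0\}}\Xi(\rr)-|D|\bar Z+\int\Sigma\dd\lambda-C\,\err,
\end{equation}
where, for $0<r\le R$,
\[
\Xi(r)=W(f)+Z-G(r,v)+\int_{p<r}(q-p)\dd\lambda+\int_0^r(2J-m).
\]

\emph{Step 3: $\Xi$ is constant.} We have $v(r)-v(q)=\nu(r,q)+(q-r)$. By part a) of Lemma \ref{weights},
\[
G(r,v)=\Pi+\int_{p<r<q}(q-r)\dd\lambda,\qquad\int_{p<r}(q-p)\dd\lambda=\int_0^rm+\int_{p<r<q}(q-r)\dd\lambda .
\]
Therefore $\Xi=W(f)+Z-\Pi+2\int_0^rJ$. By \eqref{ode},
\[
Z'=-2Z/r-2J-W(f)',
\]
while $\Pi'=-2Z/r$. So $\Xi$ is constant. Its value is $-\Pi(0)\le0$, so we may integrate over all of $D$ in \eqref{almost}. Averaging $\Xi$ against $r\dd r$ and using \eqref{total}, we get
\[
\Xi-\bar Z=\int_0^R\big(W(f)+2v^2f^2-Z\big)r\dd r=b^{-1}g_\circ(b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Truncating $|u|$ at $1$ does not increase the energy. By density, we may then assume that $u\in C_c^\infty(D)$ and $|u|\le1$. For $\Ab=\Ab_0$ we have $\err=0$. By Sard's theorem and Proposition \ref{growth}, $\Sigma\ge0$ holds $\lambda$-almost everywhere. Proposition \ref{lower} concludes the proof.
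\end{proof}

\section{Proof of Theorem \ref{thm2}}

\subsection{Estimates on the profile}

The function $\gamma=\beta/f^2$ is analytic in $s\in[0,1]$. We write $\gamma_0=\gamma(0)$. (For an isolated vortex, constant $\gamma$ corresponds to Clem's trial profile \cite{Cl}.)

\begin{lemma}\label{mono}
The functions $\beta$ and $\gamma$ are nondecreasing, and
\begin{equation}\label{ends}
\gamma_0\ge\frac4{7(1+3b)},\qquad b\gamma_R\le\frac{\alpha_R}{1+4\alpha_R}\le\frac15 .
\end{equation}
\end{lemma}

\begin{proof}
Let a dot denote $v^{-1}\frac{\mathrm d}{\mathrm dr}=\frac{2s}{1-s}\frac{\mathrm d}{\mathrm ds}$. Then
\[
(f^2)^{\textstyle\cdot}=2\alpha f^2,\qquad(v^2)^{\textstyle\cdot}=-1-1/s=-(2v^2+3-s).
\]
By \eqref{ric},
\begin{equation}\label{first}
v^2\dot\beta=\Theta-v^2\beta(2-\beta),\qquad v^2\dot\gamma=\frac\Theta{f^2}-v^2\gamma(4-3\beta),\qquad\frac\Theta{f^2}=\frac{1-b}{bf^2}-\frac1b+\gamma .
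\end{equation}
Since $\Theta=O(v^2)$, both $\dot\beta$ and $\dot\gamma$ are analytic up to $s=1$. Differentiating the first equation, we get
\[
T_0:=\Big(1+\frac1s\Big)\beta(2-\beta)-\frac{2\alpha f^2}b=v^2\ddot\beta+\Big(2\alpha v^2-2-\frac1s\Big)\dot\beta .
\]
Let $(r_1,r_2)$ be a maximal interval on which $\dot\beta<0$. Then $r_1>0$, and the right-hand side shows that $T_0(r_1)\le0\le T_0(r_2)$. (If $r_2=R$, note that $T_0(R)=-3\dot\beta(R)$.) But the definition of $T_0$ shows that it decreases strictly on this interval. So $\beta$ is nondecreasing.

Now set $\kappa=(14-12\beta)/(4-3\beta)$. This is a decreasing function of $\beta\in[0,1]$, with values in $[2,\frac72]$. Differentiate the second equation in \eqref{first}, and then use it to eliminate first $(1-b)/(bf^2)$ and then $v^2\gamma\beta$. The result is
\[
T=b\Big[v^2\ddot\gamma+\Big((6-8\beta+\kappa\beta)v^2-2-\frac1s\Big)\dot\gamma\Big],
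\]
where
\[
T=\kappa\big[(1-b)\gamma-(1-b\gamma)\beta\big]+b\gamma(3-s)(4-3\beta)-2(1-\beta)(1-b\gamma).
\]
The bracket in the last line equals $b\gamma\Theta\ge0$. At the endpoints,
\[
T(0)=6b\,\frac{\mathrm d\gamma}{\mathrm ds}(0),\qquad T(R)=-3b\,\dot\gamma(R).
\]
Thus, if $(r_1,r_2)$ is a maximal interval on which $\dot\gamma<0$, then $T(r_1)\le0\le T(r_2)$. The first inequality forces $b\gamma(r_1)<1$.

Regard $T$ as a function of $(s,\beta,\gamma)$. Both $T$ and the bracket increase strictly with $\gamma$. While $b\gamma<1$ and the bracket is nonnegative, both are nonincreasing in $s$ and in $\beta$, because $\kappa\ge2$. Starting from the values at $r_2$, we first raise $\gamma$ and then lower $\beta$ and $s$, to reach the values at $r_1$. This gives $T(r_1)>T(r_2)$, a contradiction.

So $\gamma$ is nondecreasing, and $T(0)\ge0\ge T(R)$. Since $\beta(0)=0$ and $\Theta_R=0$, these are the inequalities \eqref{ends}.
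\end{proof}

\begin{corollary}\label{numbers}
We have
\[
b\zeta_R\le\min\big\{b,\tfrac58(1-b)^2\big\},\qquad\alpha_R\le6.8\,b\gamma_R,\qquad\bar Z\ge0.099\,\zeta_R .
\]
\end{corollary}

\begin{proof}
The identity $\alpha_R=Q_R$ can be written as $f_R^2(1-b\gamma_R)=1-b$, or as $\gamma_R=\beta_R+\alpha_Rb\gamma_R$. By \eqref{ends}, $f_R^2\le\frac54(1-b)$. Since $\zeta_R=\gamma_Rf_R^4(1+\alpha_R)$ and $\zeta_R\le1$, the first bound follows.

Letting $r\to0$ in \eqref{first} gives $4\gamma_0f'(0)^2=(1-b)/b$. Also, $(h/f^2)'=\gamma h'\le\gamma_Rh'$. Integrating over $(0,R)$, we get
\[
\frac{\alpha_R}{f_R^2}=\frac1{f_R^2}-\gamma_R\le\frac{\ee}{2f'(0)^2}=\frac{2\ee\,b\gamma_0}{1-b}.
\]
Hence $\alpha_R\le\frac52\ee\,b\gamma_R\le6.8\,b\gamma_R$.

Finally, $v\zeta\ge2\alpha\beta vf^2\ge\frac12\gamma_0(f^4)'$. Since $\alpha\le1$, we also have $f^2\ge f_R^2h$. Therefore
\[
\bar Z\ge\frac{\gamma_0}2\int_0^R(f^4)'(1-s)\dd r=\frac{\gamma_0}2\int_0^1f^4\dd s\ge\frac{\ee^2-5}8\,\gamma_0f_R^4 .
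\]
By \eqref{ends},
\[
\frac{\gamma_R(1+\alpha_R)}{\gamma_0}\le\frac74(1+\alpha_R)\big(\beta_R+(3+\alpha_R)b\gamma_R\big)\le\frac74\,\frac{(1+\alpha_R)(1+6\alpha_R-3\alpha_R^2)}{1+4\alpha_R}\le3 .
\]
The last step is equivalent to $21\alpha_R^2(1-\alpha_R)+\alpha_R\le5$, which holds since $\alpha_R^2(1-\alpha_R)\le4/27$. Thus $\bar Z\ge(\ee^2-5)\zeta_R/24\ge0.099\,\zeta_R$.
\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{upper}
We have $g_\triangle(b)\le g_\circ(b)+b\zeta_R/300$.
\end{proposition}

\begin{proof}
\emph{Step 1: the hexagon.} Let $H$ be the Voronoi cell of the origin in $\Lambda$, and let $\mathbb D$ be the disk $\{s<1\}$. Both have area $2\pi$. The disk inscribed in $H$ is $\mathbb D_1=\{s<s_1\}$, where $s_1=\pi/(2\sqrt3)=0.906899\ldots$ We set
\[
\mathcal C=H\setminus\mathbb D_1,\qquad\mathcal C_\circ=\mathbb D\setminus\mathbb D_1,\qquad I_E[\,\cdot\,]=\frac1{2\pi}\int_E\cdot\ ,\qquad\xi=\Big(\frac ra\Big)^6=\frac1{64}\Big(\frac s{s_1}\Big)^3 .
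\]
On $H$ we have $s\le\frac43s_1$ and $\xi\le1/27$. In polar coordinates,
\[
I_H\big[(s/s_1)^k\big]=\frac1{k+1}\int_0^1\Big(1+\frac{t^2}3\Big)^k\dd t,\qquad I_{\mathbb D_1}\big[(s/s_1)^k\big]=\frac{s_1}{k+1}.
\]
Using also $v^2\le(1-s)^2/(2s_1)$ outside $\mathbb D_1$, we obtain
\begin{equation}\label{table}
\begin{gathered}
I_{\mathcal C}[\xi]<1.95\cdot10^{-3},\qquad I_H[\xi^2]<7.43\cdot10^{-5},\qquad I_{\mathcal C}[\xi^2/r^2]<2.09\cdot10^{-5},\\
I_{\mathbb D_1}[\xi^2/r^2]<2.04\cdot10^{-5},\qquad I_{\mathbb D_1}[(1-s)\xi^2/r^2]<4.54\cdot10^{-6},\\
I_{\mathcal C}[v^2]<2.44\cdot10^{-4},\qquad I_{\mathcal C_\circ}[v^2]<1.5\cdot10^{-4}.
\end{gathered}
\end{equation}

The modulus $|\theta|$ is $\Lambda$-periodic. On $H$ it equals $r\ee^{-r^2/4}\ee^\varphi$, where
\[
\varphi=-\operatorname{Re}\sum_{k\ge1}\frac{G_{6k}}{6k}z^{6k},\qquad G_{6k}=\sum_{\omega\in\Lambda\setminus\{0\}}\omega^{-6k}.
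\]
We have the classical value $a^6G_6=\Gamma(1/3)^{18}/(8960\pi^6)<5.864$. For $k\ge2$, we have $a^{6k}|G_{6k}|\le\sum|\omega/a|^{-12}<6.01$. Hence
\[
|\varphi|\le\xi,\qquad r|\nabla\varphi|\le6.1\,\xi\qquad\text{on }H .
\]
Both $\varphi$ and $\partial_r\varphi$ have mean zero on the circles centered at $0$ in $\mathbb D_1$.

\emph{Step 2: the trial state.} Extend $f$ to $r>R$ by $f^2=f_R^2h^{\alpha_R}$, so that $\beta=\beta_R$ there. Then $f\le f_R$ and $0\le\beta\le\beta_R$ on $H$. Let $u/\theta$ be the positive $\Lambda$-periodic function for which
\[
|u|^2=f^2(1+w)\quad\text{on }H,\qquad w=\ee^{2\alpha_R\varphi}-1 .
\]
It is Lipschitz, since $r=\dist(\cdot,\Lambda)$ on $H$ and $|\theta|$ is periodic. We have
\[
|w|\le2.08\,\alpha_R\xi,\qquad1+w\le1.077,\qquad0\le\langle w\rangle\le2.2\,\alpha_R\xi^2,
\]
where $\langle\cdot\rangle$ is the mean over a circle in $\mathbb D_1$ centered at $0$.

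Since $\theta$ lies in the lowest Landau level,
\[
\int_H|\nabla_{\Ab_0}u|^2=\int_H\big(|u|^2+|\theta|^2|\nabla(u/\theta)|^2\big).
\]
Put $U(X)=(X-1+b)^2/(2b)$. Comparing with \eqref{bog}, we get $(g_\triangle-g_\circ)/b\le\mathsf K+\mathsf P$, where
\[
\mathsf K=I_H\big[(1+w)f^2|\beta v\,e_r+\beta_R\nabla\varphi|^2\big]-I_{\mathbb D}[f^2\beta^2v^2],
\]
\[
\mathsf P=I_H\big[U(f^2(1+w))\big]-I_{\mathbb D}[U(f^2)].
\]
We set $A_1=2\alpha_R\beta_Rf_R^2$ and $A_2=\beta_R^2f_R^2$, so that $A_1+A_2=\zeta_R$.

\emph{Step 3: the kinetic term.} On $\mathbb D_1$, we expand the square and average over circles. The difference of the two integrands is then at most
\[
A_2\big(2.2\,v^2+2\cdot2.08\cdot6.1\,v/r+1.077\cdot6.1^2/r^2\big)\xi^2\le A_2\big(28(1-s)+40.1\big)\xi^2/r^2 .
\]
On $\mathcal C$, the first integrand is at most $1.077A_2(|v|+6.1\xi/r)^2$. We drop the negative contribution of $\mathcal C_\circ$. By \eqref{table} and Minkowski's inequality,
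\[
\mathsf K\le(0.95+2.04)\cdot10^{-3}A_2 .
\]

\emph{Step 4: the potential term.} Let $\delta=f_R^2-f^2\ge0$, so that $U'(f^2)=\beta_R-\delta/b$. Since $|H|=|\mathbb D|$,
\[
\mathsf P=I_H\Big[U'(f^2)f^2w+\frac{f^4w^2}{2b}\Big]+I_{H\setminus\mathbb D}\big[U(f^2)-U(f_R^2)\big]+I_{\mathbb D\setminus H}\big[U(f_R^2)-U(f^2)\big].
\]
Corollary \ref{numbers} gives $\alpha_Rf_R^2\le6.8\,b\beta_R$. Therefore:
\begin{itemize}
\item on $H$, $f^4w^2/(2b)\le7.4A_1\xi^2$;
\item on $\mathbb D_1$, $U'(f^2)f^2\langle w\rangle\le1.1A_1\xi^2$;
\item on $\mathcal C$, $U'(f^2)f^2w\le1.04A_1\xi+0.53\,\beta_R\delta$;
\item on $H\setminus\mathbb D$, $\delta\le\alpha_Rf_R^2|\log h|\le0.02\,\alpha_Rf_R^2\le0.14\,b\beta_R$, and so
\[
U(f^2)-U(f_R^2)=-\beta_R\delta+\frac{\delta^2}{2b}\le-0.53\,\beta_R\delta;
\]
\item on $\mathbb D\setminus H$, $U(f_R^2)-U(f^2)\le\beta_R\delta$ by convexity.
\end{itemize}
On $\mathcal C_\circ$, we have $\beta_R\delta\le\zeta_R(1-h)\le\zeta_R|\log h|\le\zeta_Rv^2$. By \eqref{table},
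\[
\mathsf P\le A_1\big(1.04\,I_{\mathcal C}[\xi]+8.5\,I_H[\xi^2]\big)+\zeta_RI_{\mathcal C_\circ}[v^2]\le2.7\cdot10^{-3}A_1+1.5\cdot10^{-4}\zeta_R .
\]
Altogether, $\mathsf K+\mathsf P\le3.15\cdot10^{-3}\zeta_R\le\zeta_R/300$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The chain of inequalities follows from Theorem \ref{thm1}, Proposition \ref{upper} and Corollary \ref{numbers}. By \eqref{lll}, $(1-b)^2/480\le|g_\circ|/200$. Hence $g_\triangle\le0.995\,g_\circ\le0.995\,g$.
\end{proof}

\section{Vortex Degrees and Proof of Theorem \ref{thm3}}

We now use the term $\int\Sigma\dd\lambda$ in Proposition \ref{lower}, which was discarded in the proof of Theorem \ref{thm1}. Below, $C$ denotes constants that do not depend on $\eps$ or on the minimizer.

\subsection{Scaling}

Let $D=\sqrt b\,\eps^{-1}\Omega$, so that $N=|D|/2\pi=N_\eps$, and set
\[
\psi(x)=\Psi_*(\eps x/\sqrt b),\qquad\Ab(x)=\sqrt b\,\eps^{-1}\Ab_*(\eps x/\sqrt b).
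\]
By \eqref{bulk},
\[
\cG_b(\psi,\Ab;D)\le(g(b)+o(1))|D|,\qquad\int_D|\nabla_\Ab\psi|^2\le CN,\qquad\err\le C\eps N .
\]
Let $u=\chi\psi$, where $\chi\in C_c^\infty(D;[0,1])$ is a nondecreasing function of the distance to $\partial D$, with $|\nabla\chi|\le2$ and $\chi=1$ at distance at least $1$. By the Cauchy-Schwarz inequality, this cutoff increases the energy by at most $CN^{3/4}$. Propositions \ref{lower} and \ref{upper} then give
\begin{equation}\label{budget}
\int(\Sigma+3\,\err)\dd\lambda\le2\pi N\Big(\frac{\zeta_R}{300}+o(1)\Big).
\end{equation}
The integrand is nonnegative by Proposition \ref{growth}.

\subsection{Choice of the level and of the time}

We first claim that
\begin{equation}\label{twofifths}
\int_p^q\varpi_q\dd r\ge\frac25\int_p^q\phi_q\dd r .
\end{equation}
The function $\phi_q$ is convex and decreasing, and vanishes at $q$. So it maps Lebesgue measure on $(p,q)$ to a superposition of uniform measures on intervals $[0,c]$, with $c\le1$. For each of these, the ratio of the integrals of $\min\{t/2,2-2t\}$ and of $t$ is at least its value at $c=1$, which is $2/5$. This proves \eqref{twofifths}.

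For $\tau>0$, let $\bar\varpi(p,q)=\int_p^{q-\tau}\varpi_q$ if $\tau\le p<q-\tau$, and $\bar\varpi(p,q)=0$ otherwise. By \eqref{total} and \eqref{twofifths}, we can fix $\tau$, depending only on $b$, such that
\[
\int\bar\varpi\dd\lambda\ge0.39\,\bar Z\ge0.0386\,\zeta_R .
\]
The last step uses Corollary \ref{numbers}. For small $\eps$, \eqref{budget} becomes
\[
\int(\Sigma+3\,\err)\dd\lambda\le0.09\cdot2\pi N\int\bar\varpi\dd\lambda .
\]
Since $\bar\varpi\le R\phi_q(p)$, \eqref{cancel} and \eqref{Pbound} also give $\int P(p)\,\bar\varpi\dd\lambda\le CN$.

We apply Markov's inequality to the measure $\bar\varpi\lambda$. It yields a pair $(p,q)$ such that $\bar\varpi(p,q)>0$, $f(p)$ is a regular value of $|u|$, and
\[
\Sigma(p,q)+3\,\err\le\frac{2\pi N}{10}\,\bar\varpi(p,q),\qquad P(p)\le CN .
\]
Run the growth process from this level $p$. By Proposition \ref{growth},
\[
\int_p^{q-\tau}\varpi_q\,\cD\dd r\le\frac N{10}\int_p^{q-\tau}\varpi_q\dd r .
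\]
Hence $\cD(r)\le N/10$ at some time $r\in(p,q-\tau)$. We take the sets $K_k(r)$.

\subsection{Conclusion}

The sets $K_k(r)$ are disjoint, closed and connected. They cover $\{|u|\le f(p)\}$, which contains $\{|\psi|\le t_b\}$ for $t_b=f(\tau)$. The bounded ones do not meet $\{\chi=0\}\subset K_0$, so $u$ and $\psi$ have the same degrees on their boundaries.

At every time, $\sum_{k\ge0}d_k=N$. So the number of bounded sets of degree one differs from $N$ by at most $\cD$. Together with $\cD(r)\le N/10$, this proves ii).

It also shows that $n\le N+2\cD$ at all times. On $(p,q-\tau)$, the weight $\varpi_q$ is bounded below by a positive constant depending only on $\tau$. Therefore $\int_p^rn\le CN$, and \eqref{perim} gives $\sum_k\per K_k(r)\le CN$. Scaling back to $\Omega$ proves i) and completes the proof of Theorem \ref{thm3}. \qed

\begin{thebibliography}{CLWY}
\bibitem[Ab]{Ab} A. Abrikosov. On the magnetic properties of superconductors of the second group. {\it Soviet Phys. JETP} {\bf 5}:1174--1182 (1957).
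\bibitem[AS]{AS} A. Aftalion, S. Serfaty. Lowest Landau level approach in superconductivity for the Abrikosov lattice close to $H_{c_2}$. {\it Selecta Math.} {\bf 13}:183--202 (2007).
\bibitem[Bo]{Bo} E.B. Bogomolny. The stability of classical solutions. {\it Sov. J. Nucl. Phys.} {\bf 24}:449--454 (1976).
\bibitem[Br]{Br} E.H. Brandt. Properties of the ideal Ginzburg-Landau vortex lattice. {\it Phys. Rev. B} {\bf 68}:054506 (2003).
\bibitem[CLWY]{CLWY} H.-G. Chen, Y. Liu, J. Wei, W. Yang. On Brezis' open problem 2.2. arXiv:2608.15957 (2026).
\bibitem[Cl]{Cl} J.R. Clem. Simple model for the vortex core in a type II superconductor. {\it J. Low Temp. Phys.} {\bf 18}:427--434 (1975).
\bibitem[CK]{CK} M. Correggi, A. Kachmar. Existence of bulk vortices in superconductors with strong magnetic fields. arXiv preprint (2025).
\bibitem[DS]{DS} G. Di Fratta, V.V. Slastikov. The triangular Abrikosov constant and the Thomas-Fermi $\Gamma$-limit of rotating Bose-Einstein condensates. arXiv:2611.17543 (2026).
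\bibitem[FK]{FK} S. Fournais, A. Kachmar. The ground state energy of the three dimensional Ginzburg-Landau functional, Part I: Bulk regime. {\it Commun. Partial Differ. Equ.} {\bf 38}:339--383 (2013).
\bibitem[GS]{GS} S. Gustafson, I.M. Sigal. The stability of magnetic vortices. {\it Commun. Math. Phys.} {\bf 212}:257--275 (2000).
\bibitem[IN]{IN} R. Ignat, L. Nguyen. Global minimality of the degree-one Ginzburg-Landau vortex solution in the unit ball in dimensions $n\ge2$. arXiv:2609.35398 (2026).
\bibitem[Ih]{Ih} D. Ihle. Wigner-Seitz approximation for the description of the mixed state of type II superconductors. {\it Phys. Status Solidi B} {\bf 47}:423--428 (1971).
\bibitem[J]{J} R.L. Jerrard. Lower bounds for generalized Ginzburg-Landau functionals. {\it SIAM J. Math. Anal.} {\bf 30}:721--746 (1999).
\bibitem[KRA]{KRA} W.H. Kleiner, L.M. Roth, S.H. Autler. Bulk solution of Ginzburg-Landau equations for type II superconductors: upper critical field region. {\it Phys. Rev.} {\bf 133}:A1226--A1227 (1964).
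\bibitem[LN]{LN} E.H. Lieb, H. Narnhofer. The thermodynamic limit for jellium. {\it J. Stat. Phys.} {\bf 12}:291--310 (1975).
\bibitem[MS]{MS} C.B. Muratov, T.M. Simon. Wigner crystallization in the plane. arXiv:2612.00414 (2026).
\bibitem[N]{N} B. Sz.-Nagy. \"Uber Parallelmengen nichtkonvexer ebener Bereiche. {\it Acta Sci. Math. (Szeged)} {\bf 20}:36--47 (1959).
\bibitem[O1]{O1} OpenAI. Triangular minimality for planar Coulomb renormalized energy. Preprint, github.com/openai/math (2026).
\bibitem[O2]{O2} OpenAI. An atomic certificate for triangular-lattice universal optimality. Preprint, github.com/openai/math (2026).
\bibitem[PKRB]{PKRB} W.V. Pogosov, K.I. Kugel, A.L. Rakhmanov, E.H. Brandt. Approximate Ginzburg-Landau solution for the regular flux-line lattice: circular cell method. {\it Phys. Rev. B} {\bf 64}:064517 (2001).
\bibitem[Sa]{Sa} E. Sandier. Lower bounds for the energy of unit vector fields and applications. {\it J. Funct. Anal.} {\bf 152}:379--403 (1998).
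\bibitem[SS1]{SS1} E. Sandier, S. Serfaty. The decrease of bulk-superconductivity close to the second critical field in the Ginzburg-Landau model. {\it SIAM J. Math. Anal.} {\bf 34}:939--956 (2003).
\bibitem[SS2]{SS2} E. Sandier, S. Serfaty. {\it Vortices in the magnetic Ginzburg-Landau model}. Birkh\"auser Boston (2007).
\bibitem[SS3]{SS3} E. Sandier, S. Serfaty. From the Ginzburg-Landau model to vortex lattice problems. {\it Commun. Math. Phys.} {\bf 313}:635--743 (2012).
\bibitem[SM]{SM} R.R. Sari, D. Merlini. On the $\nu$-dimensional one-component classical plasma: the thermodynamic limit problem revisited. {\it J. Stat. Phys.} {\bf 14}:91--100 (1976).
\end{thebibliography}
\end{document}
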